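\documentclass[leqno,11pt]{amsart}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Pic}{Pic}
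\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Lie}{Lie}
\numberwithin{equation}{section}

\begin{document}

\title[Undecidability of the realization problem]{Undecidability of the realization problem in products of projective lines and in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homology class of a complex projective variety is called realizable over $\QQ$ if a positive multiple of it is the class of an irreducible subvariety. For surface classes in products of projective spaces, this property is characterized by the Hodge index theorem. We prove that for threefold classes it is undecidable, already in one fixed product of projective lines. More precisely, there is a line segment on which the realizable rational classes form a dense set that is not computable. We deduce the same statement for all large Grassmannians, and for Lagrangian Grassmannians, spinor varieties and complete flag varieties.
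\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

On a rational homogeneous variety, the effective classes are the non-negative combinations of Schubert classes. The realization problem, also called the algebraic Steenrod problem, asks which of them come from irreducible subvarieties. We work over $\CC$, and all varieties are irreducible.

\begin{Def}[\cite{HHMWW}]
A non-zero class $\eta\in H_{2d}(X,\QQ)$ on a smooth projective variety $X$ is {\em realizable over $\QQ$} if $c\eta=[Y]$ for some $c\in\QQ_{>0}$ and some subvariety $Y\subset X$. We shorten this to {\em realizable}.
\end{Def}

The problem has been solved in several cases. Huh treated products of two projective spaces \cite[Theorem 21]{Huh12}. Huang, Huh, Micha\l ek, Wang and Wang treated surfaces in arbitrary products of projective spaces \cite[Theorem 1.8]{HHMWW}. Coskun and Ross treated $G(2,n)$, and classes of dimension or codimension at most $3$ in any Grassmannian \cite{CR}. In each case the answer is a finite list of conditions on the coefficients, coming from the Hodge index theorem. See \cite{Nad} for orthogonal Grassmannians and \cite{Huh26} for a survey. We show that in general no such answer exists, because there is no algorithm that decides realizability.

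\subsection{Products of projective lines}
By \cite[Theorem 1.8]{HHMWW}, a non-zero surface class in $(\PP^1)^n$ is realizable exactly when its matrix of multidegrees has non-negative entries and at most one positive eigenvalue. Our main result concerns the next dimension.

\begin{Thm}\label{main}
For every sufficiently large $n$, there are classes $\alpha,\beta\in H_6((\PP^1)^n,\ZZ)$ such that the set
$$\Lambda=\{r\in\QQ\cap[0,1]\mid (1-r)\alpha+r\beta\text{ is realizable}\}$$
is not computable. Moreover, both $\Lambda$ and its complement in $\QQ\cap[0,1]$ are dense in $[0,1]$.
\end{Thm}

Every class on this segment is a limit of realizable classes. It therefore satisfies the Hodge--Riemann inequalities, and every other closed condition that holds for realizable classes.

Recall that a {\em realizable volume polynomial} is a non-negative rational multiple of $\int_Y(\sum x_iD_i)^{\dim Y}$, where the $D_i$ are semiample divisors on a projective variety $Y$ \cite{GHMSW,Huh26}.

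\begin{Cor}\label{maincor}
Fix a sufficiently large $n$.
\begin{enumerate}
\item No algorithm decides whether a class in $H_6((\PP^1)^n,\QQ)$ is realizable, even if the input is known to be a limit of realizable classes.
\item For a primitive realizable class $\eta\in H_6((\PP^1)^n,\ZZ)$, let $m(\eta)$ be the least positive integer such that $m(\eta)\eta$ is the class of a subvariety. Then $m(\eta)$ is not bounded by a computable function of $\eta$.
\item No algorithm decides whether a cubic form in $\QQ[x_1,\dots,x_n]$ is a realizable volume polynomial over $\CC$.
\end{enumerate}
\end{Cor}

The dimension $3$ is optimal by the result on surfaces quoted above. Our proof does not give an explicit value of $n$.

Two undecidability theorems are close to ours. Boege and Yashfe proved that algebraic matroids, which are the supports of realizable classes in products of projective lines, cannot be recognized algorithmically \cite{BY}. This is a phenomenon of positive characteristic. Over $\CC$, algebraic matroids are linear \cite{Ing} and can be recognized. By \cite[Theorem 6.1]{HS}, volume polynomials of convex bodies cannot be recognized either. That theorem concerns a different set of polynomials, and we do not use it.

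\subsection{Grassmannians and flag varieties}
A product of projective lines occurs as a component of the fixed locus of a one-parameter subgroup in many homogeneous spaces. This allows us to transport Theorem \ref{main}.

\begin{Thm}\label{mainG}
For every sufficiently large $n$, each of the following varieties carries two integral homology classes $\alpha,\beta$ of equal dimension for which the conclusion of Theorem \ref{main} holds:
\begin{enumerate}
\item every Grassmannian $G(k,m)$ with $k\geq n$ and $m-k\geq n$, in a codimension that does not depend on $k$ and $m$;
\item the Lagrangian Grassmannian $LG(2n,4n)$ and the spinor variety $OG(2n,4n)$;
\item the variety of complete flags in $\CC^{2n}$, in dimension $3$.
\end{enumerate}
\end{Thm}

Coskun and Ross ask whether a certain family of Hodge--Riemann conditions characterizes the realizable classes in Grassmannians, and what the other restrictions are if it does not \cite[Question 1.7]{CR}. By Theorem \ref{mainG}, no family of closed conditions characterizes these classes, and neither does any criterion that can be checked by an algorithm.

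\subsection{The method}
A Schubert class is multi-rigid when all representatives of its multiples are sums of Schubert varieties \cite{Bry,Hon,RT,CRb}. In $(\PP^1)^n$ one can always modify a subvariety by finite correspondences on the factors, so the best one can ask for is multi-rigidity up to such modifications. We give a threefold in $(\PP^1)^{18}$ with this property, whose coordinates record one addition and one multiplication (Theorem \ref{rigid}). This is an elementary counterpart of the group and field configurations used by Evans and Hrushovski \cite{EH1,EH2}.

As in the study of flag varieties in \cite{LSY}, we control a representative of a class through its images under projections. Using many projections onto the rigid threefold, we force arbitrary polynomial equations in the manner of von Staudt and Mn\"ev \cite{Mne}. This reduces the existence of complete curves with prescribed degrees on a quasi-projective variety to the realization problem (Theorem \ref{universal}).

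Finally we encode Diophantine equations by complete curves in extensions of abelian varieties. The mechanism is that of Serre's example of a non-split extension of an elliptic curve \cite[Chapter VI, \S3]{Har}. The use of elliptic curves to interpret the integers goes back to Denef \cite{Den}. The main difficulty is that the class to be tested must not depend on the unknown solution of the equation. We achieve this by dividing by a finite group, which removes all divisor classes that detect the solution.

\subsection*{Organization of the paper}
In \S\ref{sec-prelim}, we fix notation. In \S\ref{sec-rigid}, we construct the rigid threefold. In \S\ref{sec-curves}, we pass from curves to threefold classes. In \S\ref{sec-dioph}, we pass from Diophantine equations to curves, and prove Theorem \ref{main} and Corollary \ref{maincor}. In \S\ref{sec-homog}, we prove Theorem \ref{mainG}.

\section{Preliminaries}\label{sec-prelim}

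This section collects the facts on multidegrees and Diophantine sets that we need. Our reference for intersection theory is \cite{Ful}.

\subsection{Multidegrees}
Let $L$ be a finitely generated field of transcendence degree $r$ over $\CC$. For $f_1,\dots,f_r\in L$, put
$$\deg_L(f_1,\dots,f_r)=[L:\CC(f_1,\dots,f_r)]$$
if the $f_i$ are algebraically independent, and $\deg_L(f_1,\dots,f_r)=0$ otherwise. Independence of functions always means algebraic independence over $\CC$. It is equivalent to linear independence of their differentials.

For a finite set $I$, let $h_i$ be the pull-back to $(\PP^1)^I$ of the class of a point of the $i$-th factor, and put $h_B=\prod_{i\in B}h_i$. A class $\eta\in H_6((\PP^1)^I,\QQ)$ is determined by its {\em multidegrees} $d_B(\eta)=\int_\eta h_B$, where $|B|=3$. For a threefold $Y$ with coordinate functions $f_i$, we have
$$d_{\{i,j,k\}}(Y)=\deg_{\CC(Y)}(f_i,f_j,f_k).$$
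In particular, the ray spanned by $[Y]$ determines which subsets of the $f_i$ are independent.

For non-constant elements $f,g$ of an extension of $\CC$, we write $f\sim g$ if they are algebraically dependent. In that case we put
$$m(f,g)=\frac{[\CC(f,g):\CC(f)]}{[\CC(f,g):\CC(g)]}.$$

\begin{Lem}\label{scaling}
If $f_i\sim g_i$ in $L$ for $1\leq i\leq r$, then
$$\deg_L(f_1,\dots,f_r)=\deg_L(g_1,\dots,g_r)\prod_i m(f_i,g_i).$$
\end{Lem}
\begin{proof}
We may assume that the $f_i$ are independent. The field generated by all $f_i$ and $g_i$ is then the function field of the product of the curves with function fields $\CC(f_i,g_i)$. Its degree over $\CC(f_1,\dots,f_r)$ is $\prod_i[\CC(f_i,g_i):\CC(f_i)]$, and similarly for the $g_i$.
\end{proof}

The degree of a map $\psi$ from a smooth projective curve to a projective space is $\deg\psi^*\cO(1)$.

\begin{Lem}\label{polar}
Let $C$ be a smooth projective curve, let $z_1,\dots,z_r\in\CC(C)$, and let $u$ be a variable. Put $y=u^{r+1}+z_1u^r+\dots+z_ru$. Then $\deg_{\CC(C)(u)}(y,u)$ is the degree of the map $(1:z_1:\dots:z_r)$.
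\end{Lem}
\begin{proof}
The first number is the degree of the polar divisor of $y$ on the curve $C_{\CC(u)}$. This divisor is the maximum of the polar divisors of the $z_j$.
\end{proof}

\subsection{Diophantine sets}
A subset of $\ZZ^k$ or $\QQ$ is {\em listable} if an algorithm enumerates it, and {\em computable} if an algorithm decides membership in it. There are listable sets of primes that are not computable. We use the theorem of Davis, Putnam, Robinson and Matiyasevich.

\begin{Thm}[{see \cite{Dav}}]\label{dprm}
Every listable subset of $\ZZ^k$ is a coordinate projection of the set of integer zeros of a polynomial with integer coefficients.
\end{Thm}

Every integer is a difference of two non-zero integers. Hence for every listable set $D\subset\QQ_{>0}$ there is an integer polynomial $f$ such that
\begin{equation}\label{dioph}
D=\{a_1/a_2\mid a_1,\dots,a_m\in\ZZ\setminus\{0\},\ f(a_1,\dots,a_m)=0\}.
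\end{equation}

\section{A rigid threefold}\label{sec-rigid}

In this section, we describe all irreducible representatives of the multiples of one particular class. Let $\Phi=\Phi(x,y,w)$ be the following set of $18$ rational functions:
\begin{gather*}
x,\quad y,\quad w;\\
x-y,\quad x-w,\quad y-w,\quad x+y-w,\quad x+y;\\
x/y,\quad x/w,\quad y/w,\quad xy/w,\quad xy;\\
(x+y)/w,\quad (x-w)/y,\quad xy/w^2,\quad xy/w-x,\quad xy/w-w.
\end{gather*}
Let $Y_\Phi\subset(\PP^1)^\Phi$ be the threefold that they parametrize.

\begin{Ex}
The differentials of these functions at a general point are linear forms on $\CC^3$. They parametrize another threefold in $(\PP^1)^\Phi$, whose non-zero multidegrees occur in the same places as those of $Y_\Phi$. So the algebraic dependences alone do not remember the multiplication. However, the non-zero multidegrees of this second threefold all equal $1$, whereas $d_{\{x/y,\,xy,\,w\}}(Y_\Phi)=2$.
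\end{Ex}

\begin{Thm}\label{rigid}
Let $Y\subset(\PP^1)^\Phi$ be a threefold whose class is a positive multiple of $[Y_\Phi]$, with coordinate functions $f_\varphi$. Then there are independent elements $x',y',w'$ in an algebraic closure of $\CC(Y)$ such that
$$f_\varphi\sim\varphi(x',y',w')\quad\text{for all }\varphi\in\Phi.$$
\end{Thm}
\begin{proof}
A subset of the $f_\varphi$ is independent exactly when the corresponding subset of $\Phi$ is. Choose a smooth point $p\in Y$ at which all $f_\varphi$ are regular and every independent subset of them has linearly independent differentials. We work with analytic germs at $p$, in the coordinates $f_1=f_x$, $f_2=f_y$, $f_3=f_w$. A germ is {\em algebraic} if it is algebraic over $\CC(Y)$. We write $\omega\parallel\omega'$ for proportional $1$-forms. We will use the following observation several times.

\smallskip
\noindent $(*)$ Suppose that $\varphi\in\Phi$ is algebraic over each of two independent pairs in $\Phi$, and that the two pairs together have transcendence degree $3$. Then $df_\varphi$ spans the intersection of the two planes spanned by the corresponding differentials.
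\smallskip

{\bf Step 1.} We construct additive and multiplicative coordinates. The differentials of $f_{x-y}$, $f_{x-w}$, $f_{y-w}$ are proportional to $df_i-s_{ij}df_j$ for $(i,j)=(1,2),(1,3),(2,3)$ respectively. Here $s_{ij}$ is an invertible algebraic germ that depends only on $f_i$ and $f_j$. These three differentials are linearly dependent, so $s_{13}=s_{12}s_{23}$. Setting $f_2=f_2(p)$ in this identity gives $s_{13}=a_3/a_1$, where $a_i$ is an invertible algebraic function of $f_i$. The germ $a_2:=a_1s_{12}=a_3/s_{23}$ depends neither on $f_3$ nor on $f_1$. Thus $s_{ij}=a_j/a_i$ in all three cases.

Let $u_i$ be the primitive of $a_i\,df_i$ that vanishes at $p$. Then
\begin{equation}\label{add1}
df_{x-y}\parallel du_1-du_2,\qquad df_{x-w}\parallel du_1-du_3,\qquad df_{y-w}\parallel du_2-du_3.
\end{equation}
Apply $(*)$ to $x+y-w$ with the pairs $(x,y-w)$, $(y,x-w)$, and then to $x+y$ with the pairs $(x,y)$, $(w,x+y-w)$. We obtain
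\begin{equation}\label{add2}
df_{x+y-w}\parallel du_1+du_2-du_3,\qquad df_{x+y}\parallel du_1+du_2.
\end{equation}
The same argument applies to the third row of $\Phi$. It gives local coordinates $v_i=v_i(f_i)$, vanishing at $p$ and with $dv_i/df_i$ algebraic, such that the differentials of $f_{x/y}$, $f_{x/w}$, $f_{y/w}$, $f_{xy/w}$, $f_{xy}$ are proportional to those of
\begin{equation}\label{mult}
v_1-v_2,\qquad v_1-v_3,\qquad v_2-v_3,\qquad v_1+v_2-v_3,\qquad v_1+v_2.
\end{equation}

{\bf Step 2.} Put $\alpha_i=du_i/dv_i$. This is an invertible algebraic germ, which we regard as a function of $u_i$. We claim that the three derivatives $d\alpha_i/du_i$ are equal to one constant $\kappa$.

The vector field $\sum\partial/\partial v_i=\sum\alpha_i\,\partial/\partial u_i$ annihilates $f_{x/w}$ and $f_{y/w}$. It therefore annihilates $f_{(x+y)/w}$ and $f_{(x-w)/y}$, which are algebraic over these two functions. By \eqref{add2}, we can write $f_{(x+y)/w}=H(u_1+u_2,u_3)$, and the first partial derivative $H_1$ is invertible. Hence
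$$\alpha_1+\alpha_2=-\alpha_3H_2/H_1$$
is a function of $u_1+u_2$ and $u_3$. Applying $\partial/\partial u_1-\partial/\partial u_2$ gives $d\alpha_1/du_1=d\alpha_2/du_2$. In the same way, $f_{(x-w)/y}$ shows that $\alpha_1-\alpha_3$ is a function of $u_1-u_3$ and $u_2$, so $d\alpha_1/du_1=d\alpha_3/du_3$. Equal functions of different variables are constant, which proves the claim.

{\bf Step 3.} We show that $\kappa\neq0$. For four pairwise independent elements of a finitely generated field $L$ of transcendence degree $2$, put
$$R(g_1,g_2,g_3,g_4)=\frac{\deg_L(g_1,g_2)\deg_L(g_3,g_4)}{\deg_L(g_1,g_3)\deg_L(g_2,g_4)}.$$
This number does not change under finite extensions of $L$. By Lemma \ref{scaling}, it does not change when each $g_i$ is replaced by an equivalent element.

Let $L$ be generated by the $f_\varphi$ with $\varphi\in\Phi\cap\CC(x,y)$. For two such functions,
$$d_{\{\varphi,\varphi',w\}}(Y)=[\CC(Y):L(f_w)]\cdot\deg_L(f_\varphi,f_{\varphi'}).$$
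So the values of $R$ on these functions are ratios of multidegrees, and can be computed on $Y_\Phi$. This gives
\begin{equation}\label{onetwo}
R(f_x,f_y,f_{x-y},f_{x+y})=1,\qquad R(f_x,f_y,f_{x/y},f_{xy})=2.
\end{equation}

Suppose that $\kappa=0$. Then the $\alpha_i$ are constants and $u_i=\alpha_iv_i$. In the $(f_1,f_2)$-plane, the germs $\{v_1=v_2\}$ and $\{u_1=u_2\}$ are level curves of $f_{x/y}$ and $f_{x-y}$. They are therefore graphs $f_1=A(f_2)$ and $f_2=B(f_1)$ of algebraic functions. Consider the algebraic germ of automorphism
$$\theta(f_1,f_2)=(f_1,B(A(f_2))).$$
We have $\theta^*u_1=\alpha_1v_1$ and
$$\theta^*u_2=u_1(A(f_2))=\alpha_1v_1(A(f_2))=\alpha_1v_2.$$
By \eqref{add1}, \eqref{add2} and \eqref{mult}, the field embedding $\theta^*$ takes $f_x,f_y,f_{x-y},f_{x+y}$ to algebraic germs equivalent to $f_x,f_y,f_{x/y},f_{xy}$ respectively. This contradicts \eqref{onetwo}.

{\bf Step 4.} Put $(x',y',w')=(\alpha_1,\alpha_2,\alpha_3)/\kappa$. These germs are algebraic. Their differentials are $du_1,du_2,du_3$, and their logarithmic differentials are $\kappa\,dv_1,\kappa\,dv_2,\kappa\,dv_3$. By Step 1,
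\begin{equation}\label{parallel}
df_\varphi\parallel d\varphi(x',y',w')
\end{equation}
for all $\varphi$ in the first three rows of $\Phi$. We extend \eqref{parallel} to the last row by applying $(*)$ successively with the following pairs:
$$\begin{array}{c|c|c}
\varphi&\text{first pair}&\text{second pair}\\ \hline
(x+y)/w&(x+y,\ w)&(x/w,\ y/w)\\
(x-w)/y&(x-w,\ y)&(x/w,\ y/w)\\
xy/w^2&(xy,\ w)&(x/w,\ y/w)\\
xy/w-x&(x,\ y/w)&(x/w,\ y-w)\\
xy/w-w&(xy,\ w)&(xy/w-x,\ x-w)
\end{array}$$
Both functions in \eqref{parallel} are algebraic, so they are equivalent.
\end{proof}

The theorem produces actual elements of a field from equivalence classes of functions. We now show that the ratios of these elements are canonical.

\begin{Def}
Let $\overline K$ be an algebraically closed extension of $\CC$. A quadruple $(g_1,g_2,g_3,g_4)$ in $\overline K$ {\em encodes} an element $a\in\overline K$ if there is $W\in\overline K$ such that $a,W$ are independent and
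$$g_1\sim W,\qquad g_2\sim aW,\qquad g_3\sim(a-1)W,\qquad g_4\sim a.$$
\end{Def}

\begin{Lem}\label{unique}
A quadruple encodes at most one element.
\end{Lem}
\begin{proof}
Let $(a,W)$ and $(a_1,W_1)$ both satisfy the definition, and put $V=aW$ and $V_1=a_1W_1$. Since $W_1\sim W$ and $V_1\sim V$, we have $dW_1=c\,dW$ and $dV_1=c'dV$ with $c,c'\neq0$. The forms $dV,dW$ are linearly independent and $V_1-W_1\sim V-W$, so $c=c'$. Now $a_1\sim a$ gives
$$W_1dV-V_1dW\parallel W\,dV-V\,dW,$$
that is, $a_1=a$.
\end{proof}

\section{From curves to threefolds}\label{sec-curves}

In this section, we attach a threefold class to each curve class on a quasi-projective variety $X$. A {\em complete curve} in $X$ is a non-constant morphism from a smooth projective curve $C$ to $X$. It defines a homomorphism $\gamma_C:\Pic X\rightarrow\QQ$ by taking degrees.

\begin{Thm}\label{universal}
Let $X$ be a smooth quasi-projective variety, and let $\psi_k:X\rightarrow\PP^{r_k}$ be finitely many morphisms, all defined over $\Qbar$. Assume that $r_1=1$ and that $\psi_1$ is not constant. Put $L_k=\psi_k^*\cO(1)$. Then there exist
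\begin{itemize}
\item a finite set $I$ and a linear map $\eta:\Hom(\Pic X,\QQ)\rightarrow H_6((\PP^1)^I,\QQ)$,
\item a finite set $\cN\subset\Pic X$ containing $L_1$,
\item a dense open set $\Omega\subset X$ and a closed set $F\subset X$ of codimension at least $2$, both defined over $\Qbar$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item If a complete curve $C$ meets $\Omega$, misses $F$ and has $\gamma_C(L_1)>0$, then $\gamma_C$ is positive on $\cN$ and $\eta(\gamma_C)$ is realizable.
\item If $\gamma\in\Hom(\Pic X,\QQ)$ is positive on $\cN$ and $\eta(\gamma)$ is realizable, then there are a complete curve $C$ in $X$ and $c>0$ with $\gamma_C(L_k)=c\gamma(L_k)$ for all $k$.
\end{enumerate}
\end{Thm}

\subsection{Construction of the class}\label{construction}
We add two morphisms to the list of the $\psi_k$. The first is a locally closed embedding $\psi_{\rm emb}$ of $X$ into a projective space, with closure $\overline X$. The second, $\psi_{\rm bd}$, is given by forms of a common degree $e_0$ whose common zero set in $\overline X$ is $\overline X\setminus X$. Thus $L_{\rm bd}=L_{\rm emb}^{\otimes e_0}$. We may assume that each $r_k\geq1$, and that the zeroth coordinate of each $\psi_k$ is not identically zero.

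Choose a dense affine open set $U\subset X$ on which these zeroth coordinates do not vanish, and a number field $k_0$ over which all the data are defined. Let $A$ be the coordinate ring of $U$ over $k_0$. It is a finitely generated $\QQ$-algebra. On $U$ we write
$$\psi_k=(1:z_{k1}:\dots:z_{kr_k}),\qquad z_{kj}\in A,\qquad t=z_{11}.$$

There is a finite set $R_0\subset A$, containing $0$, $1$ and all $z_{kj}$, with the following property.

\smallskip
\noindent $(**)$ A map from $R_0$ to a field of characteristic zero extends to a ring homomorphism on $A$, provided that it sends $1$ to $1$ and preserves the relations $c_1+c_2=c_3$ and $c_1c_2=c_3$ that hold in $R_0$.
\smallskip

\noindent Indeed, take a finite presentation of $A$ over $\QQ$ whose generators include the $z_{kj}$. Write each relation as an equality of polynomials with non-negative integer coefficients. Let $R_0$ consist of $0$, $1$, the generators, and all intermediate values in the evaluation of these polynomials.

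Put
$$R=\{c_1+tc_2\mid c_1,c_2\in R_0\}\cup\{c_1c_2\mid c_1,c_2\in R_0\},$$
so that $R$ contains $R_0$ and $tR_0$. Let $u,w$ be coordinates on $\Aff^2$. Let $\cQ$ be the finite set of polynomials
$$tu^e+c_1u^{e-1}+\dots+c_e,\qquad 1\leq e\leq1+\max_kr_k,\quad c_j\in R.$$
Put
$$y_k=u^{r_k+1}+z_{k1}u^{r_k}+\dots+z_{kr_k}u.$$
Note that $ty_k\in\cQ$.

\begin{Def}
The {\em listed pairs} are the following pairs of functions on $U\times\Aff^2$:
\begin{itemize}
\item[(P1)] $(p,\ u+c)$, for $p\in\cQ$ and $c\in R$;
\item[(P2)] $(tu+c_1,\ wu+c_2)$, for $c_1,c_2\in R$;
\item[(P3)] $(u+c,\ t)$ for $c\in R$, and $(y_k,\ t)$ for all $k$.
\end{itemize}
\end{Def}

\begin{Lem}\label{independent}
Let $(a,b)$ be a listed pair, and let $C\subset U$ be a curve on which $t$ is not constant. Then $a,b,w$ are independent on $C\times\Aff^2$.
\end{Lem}
\begin{proof}
Near a general point of $C$ we use $t$ as a coordinate. The Jacobian $\partial_ta\,\partial_ub-\partial_ua\,\partial_tb$ is a polynomial in $u$. Its leading term is $u^e$ in case (P1) and $wu$ in case (P2). In case (P3) it equals $-\partial_ua$. So it is not identically zero.
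\end{proof}

In particular $aw,bw,w$ are independent on $X\times\Aff^2$, and we can substitute them into $\Phi$. Define
$$I=\bigcup_{(a,b)\text{ listed}}\Phi(aw,bw,w)\subset\CC(X)(u,w).$$
This set contains $w$ and both entries of every listed pair. Let $\cZ\subset X\times(\PP^1)^I$ be the closure of the image of $X\times\Aff^2$ under the projection to $X$ and the functions in $I$. Since $u,w\in I$, it is birational to $X\times\Aff^2$. Let $\pi:\cZ\rightarrow X$ be the projection, which is proper. For a three-element set $B\subset I$, put
$$M_B=\pi_*(h_B\cap[\cZ])\in CH^1(X)=\Pic X.$$
We define $\eta$ and $\cN$ by
$$d_B(\eta(\gamma))=\gamma(M_B),\qquad\cN=\{L_1\}\cup\{M_{\{aw,bw,w\}}\mid(a,b)\text{ listed}\}.$$

\begin{Lem}\label{classes}
The following identities hold in $\Pic X$, written additively.
\begin{enumerate}
\item $M_{\{t,g_1,g_2\}}=\delta L_1$, where $\delta$ is the degree of $\CC(X)(u,w)$ over $\CC(X)(g_1,g_2)$ if this is finite, and $\delta=0$ otherwise.
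\item $M_{\{y_k,u,w\}}=L_k$.
\item If $(a,b)$ is listed and $B\subset\Phi$ has three elements, then $M_{B(aw,bw,w)}=d_B(Y_\Phi)M_{\{aw,bw,w\}}$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) On $\cZ$ we have $h_t=\pi^*L_1$, so this is the projection formula.

(2) The class $h_{y_k}h_uh_w\cap[\cZ]$ is represented by the fiber of $(y_k,u,w)$ over a general point $(c,u_0,w_0)$. The varieties $\cZ$ and $U\times\Aff^2$ have a dense open set in common, and on either of them every component of a general fiber meets this set. Hence $M_{\{y_k,u,w\}}$ is the class of the closure of the divisor $\{y_k(\cdot,u_0)=c\}$ of $U$. If $s_0,\dots,s_{r_k}$ are the sections of $L_k$ that define $\psi_k$, this divisor is cut out by
$$(u_0^{r_k+1}-c)s_0+u_0^{r_k}s_1+\dots+u_0s_{r_k}.$$
The $s_j$ have no common zero. So for general $(c,u_0)$ this section does not vanish identically on any component of $X\setminus U$, and the closure is its entire zero divisor.

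(3) Let $\widetilde Y_\Phi$ be a resolution of $Y_\Phi$. It is rational, so zero-cycles of equal degree on it are rationally equivalent. Since $d_{\{x,y,w\}}(Y_\Phi)=1$, we get $h_B=d_B(Y_\Phi)h_xh_yh_w$ in the Chow ring of $\widetilde Y_\Phi$. The coordinates $\Phi(aw,bw,w)$ map $\cZ$ dominantly to $Y_\Phi$, so a proper birational modification of $\cZ$ maps to $\widetilde Y_\Phi$. Pull the identity back to this modification and push it forward to $X$.
\end{proof}

\subsection{Curves give realizations}
Let $F$ be the set of points over which the fiber of $\pi$ has dimension at least $3$. As $\cZ$ is irreducible of dimension $\dim X+2$, the set $F$ has codimension at least $2$. The generic fiber of $\pi$ is geometrically irreducible. So there is a dense open set $\Omega\subset U$, defined over $\Qbar$, such that for $x\in\Omega$ the functions in $I$ are generically defined on $\{x\}\times\Aff^2$ and parametrize $\pi^{-1}(x)$.

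\begin{proof}[Proof of Theorem \ref{universal} (1)]
Put $\cZ_C=C\times_X\cZ$. Since $X$ is smooth, every component of $\cZ_C$ has dimension at least $3$. Since $C$ misses $F$, every component dominates $C$. Since $C$ meets $\Omega$, there is only one component, and it is birational to $C\times\Aff^2$.

The refined pull-back of $[\cZ]$ along $C\rightarrow X$ is thus a positive multiple of this component. Refined pull-back commutes with proper push-forward and with Chern classes. Hence the push-forward of this cycle to $(\PP^1)^I$ has multidegrees $\gamma_C(M_B)$, and its class is $\eta(\gamma_C)$. This class is non-zero, because $M_{\{t,u,w\}}=L_1$. It is therefore a positive multiple of the class of the image of $\cZ_C$. Finally, $\gamma_C(M_{\{aw,bw,w\}})>0$ for every listed pair by Lemma \ref{independent}.
\end{proof}

\subsection{Realizations give curves}

\begin{proof}[Proof of Theorem \ref{universal} (2)]
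Let $Y\subset(\PP^1)^I$ be a threefold with $[Y]=c_0\eta(\gamma)$, where $c_0>0$. Put $K=\CC(Y)$, and let $f_g\in K$ be the coordinate function indexed by $g\in I$. Suppose that $g$, $gw$ and $(g-1)w$ belong to $I$, and that the quadruple
$$(f_w,\ f_{gw},\ f_{(g-1)w},\ f_g)$$
encodes an element of $\overline K$. We denote this element by $g'$. It is well defined by Lemma \ref{unique}, and $g'\sim f_g$.

Let $(a,b)$ be a listed pair. By Lemma \ref{classes} (3) and the positivity of $\gamma$ on $\cN$, the projection of $Y$ to the factors $\Phi(aw,bw,w)$ is a threefold whose class is a positive multiple of $[Y_\Phi]$. So Theorem \ref{rigid} applies to it. For each of the four functions
$$g=x/w,\qquad y/w,\qquad (x+y)/w,\qquad xy/w^2,$$
the set $\Phi$ contains $g$, $gw$ and $(g-1)w$. It follows that $a'$, $b'$, $(a+b)'$ and $(ab)'$ exist, and
\begin{equation}\label{operations}
(a+b)'=a'+b',\qquad(ab)'=a'b'\qquad\text{for every listed pair }(a,b).
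\end{equation}
For $c\in R$, define
$$\bar c=(u+c)'-u'.$$

{\bf Step 1.} We show that for $p=tu^e+c_1u^{e-1}+\dots+c_e\in\cQ$,
\begin{equation}\label{horner}
p'=t'(u')^e+\bar c_1(u')^{e-1}+\dots+\bar c_e.
\end{equation}
We use induction on $e$. Write $p=p_1u+c_e$, where $p_1=t$ or $p_1\in\cQ$. By \eqref{operations} we have $(p_1u)'=p_1'u'$. Both sides of the identity $p+u=p_1u+(u+c_e)$ are sums of pairs of type (P1). Hence $p'=p_1'u'+\bar c_e$, which proves \eqref{horner}.

{\bf Step 2.} We show that every $\bar c$ is algebraic over $\CC(t')$. We may assume $c\neq0$. Both sides of the identity $(tu+c)+wu=tu+(wu+c)$ are sums of pairs of type (P2). Together with \eqref{horner}, this gives
$$\bar c=(wu+c)'-(wu)'.$$
By Lemma \ref{classes} (1),
$$d_{\{t,u,wu\}}(Y)>0,\qquad d_{\{t,u,u+c\}}(Y)=d_{\{t,wu,wu+c\}}(Y)=0.$$
So $t',u',(wu)'$ are independent, and $\bar c$ is algebraic over both $\CC(t',u')$ and $\CC(t',(wu)')$. It is therefore algebraic over $\CC(t')$.

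{\bf Step 3.} We show that $c\mapsto\bar c$ extends from $R_0$ to a ring homomorphism on $A$. The sum of the pair $(u,t)$ gives $\bar t=t'$. For $c\in R_0$, the product of the pair $(u+c,t)$ gives
\begin{equation}\label{timest}
\overline{tc}=t'\bar c
\end{equation}
by \eqref{horner}. In particular $\bar1=1$. If $c_1+c_2=c_3$ in $R_0$, then
$$(tu+c_1)+(u+c_2)=(tu+c_3)+u,$$
and hence $\bar c_1+\bar c_2=\bar c_3$. For $c_1,c_2\in R_0$, the product of the pair $(tu+c_1,u+c_2)$ lies in $\cQ$, so
$$(t'u'+\bar c_1)(u'+\bar c_2)=t'(u')^2+\overline{c_1+tc_2}\,u'+\overline{c_1c_2}.$$
By Step 2, $u'$ is transcendental over the field generated by the coefficients of this equation. Comparing constant terms gives $\overline{c_1c_2}=\bar c_1\bar c_2$.

Let $K_0$ be the field generated over $\CC$ by the $\bar c$ with $c\in R_0$. It is a finite extension of $\CC(t')$. By $(**)$ we obtain a ring homomorphism $A\rightarrow K_0$.

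{\bf Step 4.} Let $\delta_k$ be the degree of the map $(1:\bar z_{k1}:\dots:\bar z_{kr_k})$ on the curve with function field $K_0$. We show that the $\delta_k$ are proportional to the $\gamma(L_k)$. The product of the pair $(y_k,t)$, together with \eqref{horner} and \eqref{timest}, gives
$$y_k'=(u')^{r_k+1}+\bar z_{k1}(u')^{r_k}+\dots+\bar z_{kr_k}u'.$$
Let $L$ be a finite extension of $K$ that contains $K_0$ and $u'$. Put $\ell=[L:K_0(u',f_w)]$, and note that $\delta_1=[K_0:\CC(t')]$. Using Lemma \ref{polar} for the last equality, we have
$$\deg_L(t',u',f_w)=\ell\delta_1,\qquad\deg_L(t',y_k',f_w)=\ell\delta_1(r_k+1),\qquad\deg_L(y_k',u',f_w)=\ell\delta_k.$$
Put $\lambda=c_0[L:K]$ and $m_g=m(f_g,g')$. By Lemmas \ref{scaling} and \ref{classes}, these three equalities become
\begin{align*}
\lambda\gamma(L_1)&=\ell\delta_1m_tm_u,\\
\lambda(r_k+1)\gamma(L_1)&=\ell\delta_1(r_k+1)m_tm_{y_k},\\
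\lambda\gamma(L_k)&=\ell\delta_km_{y_k}m_u.
\end{align*}
The first two give $m_{y_k}=m_u$. The third then gives $\delta_k=c\gamma(L_k)$, where $c=\lambda/(\ell m_u^2)$ does not depend on $k$.

{\bf Step 5.} We construct the complete curve. The homomorphism $A\rightarrow K_0$ restricts to an embedding of $k_0$ in $\CC$, which extends to an automorphism of $\CC$. Compose the inclusion $\CC\rightarrow K_0$ with this automorphism. This makes $A\rightarrow K_0$ linear over $k_0$. It does not change the valuations of $K_0$ that are trivial on $\CC$, so it does not change the $\delta_k$.

Let $C$ be the smooth projective curve with function field $K_0$ for this structure. We obtain a morphism $C\rightarrow\overline X$ that sends the generic point into $U$. The forms defining $\psi_{\rm bd}$ pull back to sections of a line bundle of degree $e_0\delta_{\rm emb}$. The map defined by these sections has degree
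$$\delta_{\rm bd}=c\gamma(L_{\rm bd})=e_0\delta_{\rm emb}.$$
So the sections have no common zero, and $C$ maps into $X$. We have $\gamma_C(L_k)=\delta_k=c\gamma(L_k)$ for all $k$. The map is not constant since $\gamma(L_1)>0$.
\end{proof}

\section{From Diophantine equations to curves}\label{sec-dioph}

In this section, we construct the varieties to which Theorem \ref{universal} is applied, and we prove the main theorem.

\subsection{Extensions of an elliptic curve}
Let $E$ be the elliptic curve $y^2=x^3-2x$, whose endomorphism ring over $\CC$ is $\ZZ[i]$. The point $(2,2)$ has infinite order by the Nagell--Lutz theorem, since its double has $x$-coordinate $9/4$. By Mordell's theorem we can fix $T\in E(\QQ)$ whose image in the lattice $E(\QQ)/\text{torsion}$ is primitive.

We identify $E$ with $\Pic^0E$ and consider the $\ZZ[i]$-module
$$\EE=\Lie(E)\times E=H^1(E,\cO_E)\times\Pic^0E.$$
After choosing a basis of $\Lie(E)$ over $\QQ$, we write its elements as $(q,S)$ with $q\in\CC$ and $S\in E$. The symbol $\equiv$ denotes equality in the $\QQ(i)$-vector space $\EE\otimes\QQ=\EE/\text{torsion}$.

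An element $\sigma\in\EE$ is the class of a torsor $\cT_\sigma$ over $E$ under $\GG_a\times\GG_m$. These torsors form a family $\cT\rightarrow\EE\times E$ over $\Qbar$, and the involution $(\sigma,P)\mapsto(-\sigma,-P)$ lifts to an involution of the torsor $\cT$. To see this, let $E^\natural$ be the extension of $E$ by $\GG_a$ with class $1$. The additive part of $\cT$ is the quotient of $\Aff^1\times E^\natural\times\GG_a$ by the action $a\cdot(q,e,c)=(q,e+a,c-qa)$ of $\GG_a$, with the involution $(q,e,c)\mapsto(-q,-e,c)$. The multiplicative part is given by the divisor $\Delta-\{0\}\times E-E\times\{0\}$ on $E\times E$, which is invariant.

For $\sigma,\sigma'\in\EE$, let $G(\sigma,\sigma')$ be the torsor over $E\times E$ obtained as the difference of ${\rm pr}_1^*\cT_\sigma$ and ${\rm pr}_2^*\cT_{\sigma'}$. For an abelian variety $A$ one has ${\rm Ext}(A,\GG_a)=H^1(A,\cO_A)$ and ${\rm Ext}(A,\GG_m)=\Pic^0A$ \cite[Chapter VII, \S3]{Ser}. So $G(\sigma,\sigma')$ is a connected algebraic group, and it is an extension of $E\times E$.

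\begin{Lem}\label{relation}
Let $\sigma,\sigma'\in\EE$, where the first coordinate of $\sigma$ is not zero, and let $r\in\QQ_{>0}$. The following are equivalent.
\begin{enumerate}
\item There is a complete curve $C\rightarrow G(\sigma,\sigma')$ whose projections $P_1,P_2:C\rightarrow E$ satisfy $\deg P_1=r\deg P_2>0$.
\item There is $\lambda\in\QQ(i)$ with $|\lambda|^2=r$ and $\sigma'\equiv\lambda\sigma$.
\end{enumerate}
When they hold, one can take $C=E$.
\end{Lem}
\begin{proof}
Let $J$ be the Jacobian of $C$. A pair of maps $P_1,P_2:C\rightarrow E$ lifts to $G(\sigma,\sigma')$ exactly when $P_1^*\sigma=P_2^*\sigma'$ in $\Lie(J)\times J$.

Assume (1). Put $\phi=P_{2*}P_1^*\in\ZZ[i]$. The dual endomorphism $P_{1*}P_2^*$ is the complex conjugate $\bar\phi$. Applying $P_{2*}$ and $P_{1*}$ to the equality above gives
$$\deg(P_2)\sigma'=\phi\sigma,\qquad\deg(P_1)\sigma=\bar\phi\sigma'.$$
The first coordinates show that $|\phi|^2=\deg(P_1)\deg(P_2)$. So $\lambda=\phi/\deg(P_2)$ satisfies (2).

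Assume (2). There are non-zero $a,b\in\ZZ[i]$ with $a/b=\lambda$ and $a\sigma=b\sigma'$ in $\EE$. Take $C=E$, $P_1=\bar a$ and $P_2=\bar b$.
\end{proof}

Put $\tau=(1,T)$ and
$$\Sigma=\{\rho\in\EE\mid\rho\equiv q\tau\text{ for some }q\in\QQ\}.$$
The number $q$ is necessarily the first coordinate of $\rho$.

\begin{Lem}\label{cayley}
Let $\rho=(q,S)$ with $q\neq i$. Then $\rho\in\Sigma$ if and only if $\rho+i\tau\equiv\lambda(\rho-i\tau)$ for some $\lambda\in\QQ(i)$ with $|\lambda|=1$.
\end{Lem}
\begin{proof}
The first coordinates force $\lambda=(q+i)/(q-i)\neq1$. This number lies in $\QQ(i)$ and has absolute value $1$ exactly when $q\in\QQ$. In that case $\lambda(\rho-i\tau)-(\rho+i\tau)\equiv(\lambda-1)(\rho-q\tau)$.
\end{proof}

\begin{Lem}\label{encode}
Let $D\subset\QQ_{>0}$ be listable. There are an integer $N$ and a locally closed subset
$$W\subset\big((\Aff^1\setminus\{i\})\times(E\setminus\{0\})\big)^N\subset\EE^N,$$
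defined over $\Qbar$, with coordinates $\rho_j=(q_j,S_j)$, such that $D$ is the set of values of $q_1$ on $W\cap\Sigma^N$.
\end{Lem}
\begin{proof}
Write $D$ as in \eqref{dioph}. Put $N=3m+1$ and $a_l=q_{3l-1}$ for $1\leq l\leq m$. Define $W$ by
$$f(a_1,\dots,a_m)=0,\qquad q_1a_2=a_1,\qquad a_l\neq0,\qquad S_{3l-1}=(q_{3l},q_{3l+1}),$$
where the last equation uses the affine coordinates of $E$. At a point of $W\cap\Sigma^N$ all $q_j$ are rational, so $S_{3l-1}\in E(\QQ)$. Moreover $S_{3l-1}=a_lT$ in $E(\QQ)\otimes\QQ$. Since $T$ is primitive, $a_l$ is an integer. Hence $q_1\in D$.

Conversely, given a solution in non-zero integers, put $S_{3l-1}=a_lT$. This determines all the $q_j$, and they are rational. Choose the remaining $S_j\neq0$ so that $(q_j,S_j)\in\Sigma$.
\end{proof}

\subsection{Hiding the solution}
The homology class in $E\times E$ of the curve in Lemma \ref{relation} determines $\lambda$. To hide $\lambda$, we split each relation in two by means of an auxiliary point $\mu$, and then forget the sign of $\mu$.

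Fix $D$ and $W$ as in Lemma \ref{encode}. Let $V\subset W$ be a smooth affine locally closed subvariety defined over $\Qbar$. For $\rho\in V$, put
$$(\sigma_0,\sigma_0')=(\tau,\rho_1),\qquad(\sigma_j,\sigma_j')=(\rho_j-i\tau,\ \rho_j+i\tau)\quad(1\leq j\leq N).$$
Every $\sigma_j$ has non-zero first coordinate. Consider the smooth affine variety
$$\cB=V\times\big((\Aff^1\setminus\{0\})\times(E\setminus\{0\})\big)^{N+1},$$
with points $(\rho,\mu_0,\dots,\mu_N)$. Let $\cG\rightarrow\cB$ be the family with fibers
$$\prod_{j=0}^NG(\sigma_j,\mu_j)\times G(\mu_j,\sigma_j').$$
It is a torsor over $\cB\times A$, where $A=(E^4)^{N+1}$. We denote the coordinates of $A$ by $P_{jl}$, where $0\leq j\leq N$ and $1\leq l\leq4$, and the coordinate axes by $E_{jl}$.

For each $j$, the involution that changes the signs of $\mu_j$, $P_{j2}$ and $P_{j3}$ lifts to $\cG$ by the involution of $\cT$. These lifts generate a group $\Gamma\cong(\ZZ/2)^{N+1}$, which acts freely on $\cB$. Therefore
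$$X=\cG/\Gamma$$
is a smooth quasi-projective variety over $\Qbar$. The functions $x\circ P_{jl}$ descend to morphisms $\psi_{jl}:X\rightarrow\PP^1$. Put $L_{jl}=\psi_{jl}^*\cO(1)$. Let $\eta$, $\cN$, $\Omega$ and $F$ be given by Theorem \ref{universal} for these morphisms, with $\psi_{01}$ listed first.

The pull-back $\Pic(\cB\times A)\rightarrow\Pic\cG$ is surjective. Its kernel is generated by the line bundles that define the $\GG_m$-torsors, and these are algebraically trivial on the fibers $\{b\}\times A$. Since $\cB$ is connected, restriction to any such fiber gives the same homomorphism $\Pic\cG\rightarrow\NS(A)$, and this homomorphism is $\Gamma$-equivariant. We obtain a homomorphism
$$\nu:\Pic X\rightarrow\NS(A)^\Gamma.$$
For $s\in\QQ_{>0}$, put $e_{03}(s)=s$, and $e_{jl}(s)=1$ for all other indices. Define
$$\gamma_s(M)=\sum_{j,l}e_{jl}(s)\,\big(\nu(M)\cdot E_{jl}\big),\qquad M\in\Pic X.$$
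Then $\gamma_s$ is an affine-linear function of $s$, and $\gamma_s(L_{jl})=2e_{jl}(s)$.

\begin{Def}
A number $s\in\QQ_{>0}$ is {\em good for $V$} if $\gamma_s$ is positive on $\cN$ and $\eta(\gamma_s)$ is realizable.
\end{Def}

\begin{Prop}\label{good}
\begin{enumerate}
\item If $s$ is good for $V$, then $s=q^2$ for some $q\in D$.
\item There is a dense open set $V^\circ\subset V$, defined over $\Qbar$, such that $q_1^2$ is good for $V$ for every $\rho\in V^\circ\cap\Sigma^N$.
\end{enumerate}
\end{Prop}
\begin{proof}
(1) By Theorem \ref{universal} (2), there is a complete curve in $X$ on which the degrees of the $L_{jl}$ are proportional to the $e_{jl}(s)$. A finite cover of it maps to $\cG$. Since $\cB$ is affine, this cover lies over a single point $(\rho,\mu)$. Apply Lemma \ref{relation} to its projections to $G(\sigma_j,\mu_j)$ and $G(\mu_j,\sigma_j')$. We obtain
\begin{equation}\label{lambdas}
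\sigma_j'\equiv\lambda_j\sigma_j,\qquad\lambda_j\in\QQ(i),\qquad|\lambda_j|^2=e_{j3}(s)\qquad(0\leq j\leq N).
\end{equation}
For $j\geq1$, Lemma \ref{cayley} gives $\rho_j\in\Sigma$. Hence $q_1\in D$. For $j=0$, the first coordinates give $\lambda_0=q_1$, so $s=q_1^2$.

(2) Let $\widetilde\Omega$ and $\widetilde F$ be the preimages of $\Omega$ and $F$ in $\cG$. There is a dense open set $\cB^\circ\subset\cB$, defined over $\Qbar$, such that for $b\in\cB^\circ$ the fiber $\cG_b$ meets $\widetilde\Omega$, and $\widetilde F\cap\cG_b$ has codimension at least $2$ in $\cG_b$. Let $V^\circ$ be the image of $\cB^\circ$ in $V$.

Let $\rho\in V^\circ\cap\Sigma^N$ and $s=q_1^2$. Then \eqref{lambdas} holds by Lemma \ref{cayley}. For each $j$, the set
$$\{\mu_j\in\EE\mid\mu_j\equiv\kappa\sigma_j\text{ for some }\kappa\in\QQ(i)\text{ with }|\kappa|=1\}$$
is Zariski dense in $\EE$. Indeed, it has infinitely many first coordinates, and over each of them it contains a coset of the torsion subgroup of $E$. So we can choose the $\mu_j$ in these sets with $b=(\rho,\mu)\in\cB^\circ$.

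Lemma \ref{relation} now gives maps from $E$ to $G(\sigma_j,\mu_j)$ and to $G(\mu_j,\sigma_j')$, with ratios of degrees $1$ and $e_{j3}(s)$ respectively. Their product is a morphism $E^{2N+2}\rightarrow\cG_b$. Any positive rational combination of the classes of the axes of $E^{2N+2}$ has a multiple represented by a smooth connected curve, namely a complete intersection for a suitable product polarization. We can therefore choose such a curve $C$ with
$$\deg(P_{jl}|_C)=c\,e_{jl}(s)\quad\text{for all }j,l,$$
where $c>0$. After a general translation in the group $\cG_b$, the image of $C$ meets $\widetilde\Omega$ and misses $\widetilde F$ \cite{Kle}. The translation does not change the class $\zeta\in H_2(A,\QQ)$ of $C\rightarrow A$.

By construction, $\zeta$ is a sum of classes supported on the surfaces $E_{j1}\times E_{j2}$ and $E_{j3}\times E_{j4}$. The $j$-th involution acts on each of these two surfaces by changing the sign of exactly one coordinate. So averaging over $\Gamma$ kills the K\"unneth components in $H_1\otimes H_1$ and fixes the others:
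$$\frac1{|\Gamma|}\sum_{g\in\Gamma}g_*\zeta=c\sum_{j,l}e_{jl}(s)[E_{jl}].$$
For $M\in\Pic X$, the class $\nu(M)$ is $\Gamma$-invariant. Hence the curve $C\rightarrow X$ satisfies
$$\gamma_C(M)=\nu(M)\cdot\zeta=c\gamma_s(M).$$
Thus $\gamma_C=c\gamma_s$ on all of $\Pic X$, and $s$ is good by Theorem \ref{universal} (1).
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to treat one value of $n$. Indeed, if the class of a threefold in $(\PP^1)^{n+1}$ comes from $(\PP^1)^n\times\{\rm pt\}$, then its last coordinate is constant.

Let $\mathcal K$ be a listable set of primes that is not computable. Put
$$D=\{a/p\mid p\in\mathcal K,\ a\in\ZZ_{>0},\ p\nmid a\},\qquad D^{(2)}=\{q^2\mid q\in D\}.$$
The set $D$ is listable. For rational numbers $0<s_0<s_1$, the set $D^{(2)}\cap[s_0,s_1]$ is not computable. This is because for every large prime $p$ one can find $a>0$ prime to $p$ with $(a/p)^2\in[s_0,s_1]$, and this number lies in $D^{(2)}$ exactly when $p\in\mathcal K$.

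Let $W$ be given by Lemma \ref{encode}. By noetherian induction, there are finitely many smooth affine subvarieties $V_1,\dots,V_h\subset W$ over $\Qbar$ such that the sets $V_k^\circ$ cover $W$. Let $\Lambda_k$ be the set of numbers that are good for $V_k$. By Proposition \ref{good},
$$\Lambda_1\cup\dots\cup\Lambda_h=D^{(2)}.$$
By shrinking an interval at most $h$ times, we find a non-empty open interval $J\subset\mathbb R_{>0}$ such that each $\Lambda_k$ is either dense in $J$ or disjoint from $J$. Choose rational numbers $s_0<s_1$ in $J$. A finite union of computable sets is computable. So there is an index $k$ for which $\Lambda_k\cap[s_0,s_1]$ is not computable. This set is not empty, and hence $\Lambda_k$ is dense in $J$.

Let $\eta$, $\cN$ and $\gamma_s$ be the data attached to $V_k$. For $M\in\cN$, the affine-linear function $s\mapsto\gamma_s(M)$ is positive on a dense subset of the open interval $J$, so it is positive on $J$. Therefore, for $s\in J\cap\QQ$, the class $\eta(\gamma_s)$ is realizable if and only if $s\in\Lambda_k$. The rational numbers outside $\Lambda_k$ are dense as well, since $\Lambda_k$ consists of squares. We take for $\alpha$ and $\beta$ the classes $\eta(\gamma_{s_0})$ and $\eta(\gamma_{s_1})$, multiplied by a common denominator.
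\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Part (1) is immediate from Theorem \ref{main}.

For (2), note that one can decide whether a given integral class is itself the class of a subvariety. Indeed, the class fixes the degree of the Chow form in the Segre embedding, so the question is a first-order sentence about $\CC$ that can be written down from the class. A computable bound on $m(\eta)$ would reduce realizability to finitely many such questions, which contradicts (1).

For (3), we show that a non-zero class $\eta\in H_6((\PP^1)^n,\QQ)$ is realizable if and only if $\sum_Bd_B(\eta)\prod_{i\in B}x_i$ is a realizable volume polynomial. One direction is clear. For the other, let the polynomial come from semiample divisors $D_i$ on a threefold $Y$. After multiplying them by a common integer, we may assume that they are base point free. Their sum $D$ is big, and $D_i^2\cdot D=0$ because no monomial is divisible by $x_i^2$. So the morphism defined by $D_i$ has image of dimension at most $1$. Hence $D_i$ is the pull-back of $\cO(1)$ under a morphism $Y\rightarrow\PP^1$. The image of $Y$ in $(\PP^1)^n$ realizes $\eta$.
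\end{proof}

\section{Rational homogeneous spaces}\label{sec-homog}

In this section, we compare the realization problem on $G/P$ with the same problem on a component of a fixed locus. Cone constructions of this kind in Grassmannians appear in \cite[\S4]{CR}. The argument with the components of a general fiber follows \cite[\S2]{HHMWW}.

\begin{Prop}\label{transfer}
Let $X=G/P$ with $G$ connected and reductive and $P$ parabolic. Let $Z$ be a connected component of the fixed locus of a one-parameter subgroup of $G$. There is an injective homomorphism $\kappa:H_*(Z,\ZZ)\rightarrow H_*(X,\ZZ)$ such that a rational class $\xi$ is realizable if and only if $\kappa(\xi)$ is. It raises dimensions by $\dim O^+-\dim Z$, where $O^+$ is the attracting set of $Z$.
\end{Prop}
\begin{proof}
The centralizer of the one-parameter subgroup acts transitively on $Z$, and $Z$ is a rational homogeneous variety. On $X$ and $Z$ we identify homology groups with Chow groups. The attracting and repelling sets $O^\pm$ of $Z$ are locally closed, and the limit maps $\rho^\pm:O^\pm\rightarrow Z$ are affine bundles \cite{BB}.

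Let $B^\pm\subset X\times Z$ be the closure of the graph of $\rho^\pm$. Denote its projections by $\pi^\pm$ and again $\rho^\pm$. By equivariance under the centralizer, $B^\pm\rightarrow Z$ is a fiber bundle with irreducible fibers. Put $\kappa^\pm=\pi^\pm_*(\rho^\pm)^*$ and $\kappa=\kappa^+$. For a subvariety $Y\subset Z$, we have $\kappa^\pm[Y]=[Y^\pm]$, where $Y^\pm$ is the closure of the preimage of $Y$ in $O^\pm$. So $\kappa$ preserves realizability.

We claim that for classes of complementary dimension on $Z$,
\begin{equation}\label{pairing}
\kappa^+(\xi)\cdot\kappa^-(\xi')=\xi\cdot\xi'.
\end{equation}
Embed $X$ equivariantly in $\PP(\bigoplus_mV_m)$, where $V_m$ has weight $m$, and suppose that $Z\subset\PP(V_a)$. Then $O^+\subset\PP(V_{\geq a})$ and $O^-\subset\PP(V_{\leq a})$, and the maps $\rho^\pm$ are induced by the linear projection to $V_a$. It follows that $Y^\pm\cap\PP(V_a)=Y$, and that $Y_1^+\cap Y_2^-=Y_1\cap Y_2$ for subvarieties $Y_1,Y_2\subset Z$. Along $Z$, the tangent bundle of $X$ is the direct sum of $TZ$ and the tangent spaces to the fibers of $O^+$ and $O^-$. So $Y_1^+$ and $Y_2^-$ are transverse when $Y_1$ and $Y_2$ are. By Kleiman's theorem \cite{Kle} this proves \eqref{pairing}. In particular $\kappa$ is injective.

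Now let $Y\subset X$ be a subvariety with $[Y]=c\kappa(\xi)$, where $c>0$. Consider
$$\mathcal I=\{(g,b)\in G\times B^-\mid\pi^-(b)\in gY\}.$$
It is a bundle over $B^-\times Y$ with fiber $P$, so it is irreducible. By Kleiman's theorem, its fiber $\mathcal I_g$ over a general $g\in G$ has the expected dimension. Hence the pull-back of $[Y]$ to $B^-$ is a positive combination of the components of $\mathcal I_g$. By the projection formula and \eqref{pairing}, the push-forward of this pull-back to $Z$ is $c\xi$, which is not zero.

The components of $\mathcal I_g$ are homologous in $B^-$. Indeed, by the Stein factorization of a resolution of $\mathcal I$ over $G$, they are birational images of fibers of one smooth proper family with connected base. So the push-forward to $Z$ of any one component is a positive multiple of $\xi$. Its image realizes $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainG}]
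Let $n$ be as in Theorem \ref{main}. By Proposition \ref{transfer}, it suffices to exhibit suitable fixed components. Write $\CC^{2n}=U_1\oplus\dots\oplus U_n$ with $\dim U_j=2$, and let $\GG_m$ act on $U_j$ with weight $j$.

(1) The subspaces $\ell_1\oplus\dots\oplus\ell_n$, where $\ell_j\subset U_j$ is a line, form a fixed component of $G(n,2n)$ isomorphic to $(\PP^1)^n$. This proves the statement for $G(n,2n)$. In general, write $\CC^m=U'\oplus\CC^{2n}\oplus U''$ with $\dim U'=k-n$, and give the three summands the weights $-1,0,1$. The subspaces $U'\oplus S$ with $S\in G(n,2n)$ form a fixed component of $G(k,m)$ whose attracting set is open. The corresponding map $\kappa$ preserves the codimension.

(2) Give $\bigoplus_j(U_j\oplus U_j^*)$ its standard symplectic or symmetric form. The subspaces $\bigoplus_j(\ell_j\oplus\ell_j^\perp)$, where $\ell_j^\perp\subset U_j^*$ is the annihilator of $\ell_j$, are maximal isotropic. They form a fixed component isomorphic to $(\PP^1)^n$.

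(3) The complete flags that refine $U_n\subset U_n\oplus U_{n-1}\subset\cdots$ form a fixed component isomorphic to $(\PP^1)^n$. It equals its own attracting set, so $\kappa$ preserves the dimension.
\end{proof}

\end{document}
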